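\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Def}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}\quad}

\begin{document}

\title{Weak well-posedness and the Euler scheme for stochastic differential equations with measurable drift\\ driven by fractional Brownian motions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider stochastic differential equations in $\RR^d$ driven by a fractional Brownian motion with Hurst parameter $H\in(\frac12,1)$. The diffusion coefficient is smooth and uniformly elliptic, and the drift is only measurable. We prove weak existence and uniqueness in law for every drift in $L^q_tL^p_x$ with $\frac1q+\frac{Hd}{p}<1-H$, which is the whole subcritical range. This includes bounded measurable drifts for all $H\in(\frac12,1)$, a case known before for additive noise and $H<(1+\sqrt5)/4$. For bounded drifts we show that the Euler scheme converges in total variation at the rate $n^{H-1}$ when the noise is additive, and at the rate $n^{H-1}+n^{1-2H}$ in general. Neither exponent can be improved. The proofs rest on a decomposition of the noise which makes the dynamics conditionally Markovian along any partition of the time interval, with constants that do not depend on the partition.
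\end{abstract}

\section{Introduction}

The object of this paper is the $\RR^d$-valued stochastic differential equation (SDE)
\begin{equation}\label{sde}
X_t=x+\int_0^t b(s,X_s)\,ds+\int_0^t\sigma(X_s)\,dB_s,\qquad t\in[0,1].
\end{equation}
Here $B$ is an $m$-dimensional fractional Brownian motion (fBm) with Hurst parameter $H\in(\frac12,1)$, and the last integral is a Young integral. By scaling, the choice of the time horizon is no restriction. We always assume that
\begin{equation}\label{ell}
\sigma\in C_b^\infty(\RR^d;\RR^{d\times m}),\qquad \sigma\sigma^*\ge\lambda_0 I\quad\text{for some }\lambda_0>0.
\end{equation}
The drift $b$ is a Borel function with no continuity.

For smooth coefficients the time discretization of \eqref{sde} is well understood. Let $b$ be independent of time and put $h=1/n$. The Euler scheme
\begin{equation}\label{euler}
X^n_{(i+1)h}=X^n_{ih}+h\,b(X^n_{ih})+\sigma(X^n_{ih})(B_{(i+1)h}-B_{ih}),\qquad X^n_0=x,
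\end{equation}
has exact strong rate $n^{1-2H}$; see \cite{NN,HLN1}. Hu, Liu and Nualart \cite{HLN2} proved that the Crank-Nicolson scheme improves this to $n^{1/2-2H}$. For $m=1$ they obtained $n^{-1/2-H}$, the leading error being then due to the interaction between the drift and the noise. For additive noise, Butkovsky, Dareiotis and Gerencs\'er \cite{BDG} established strong rates for \eqref{euler} when $b$ is only H\"older continuous of order $\alpha>1-\frac1{2H}$.

Below this order the equation itself is poorly understood. The threshold goes back to Nualart and Ouknine \cite{NO}, and it is also the limit of the theories of strong uniqueness in \cite{CG,GG,DG}. It is the point at which $t\mapsto b(X_t)$ loses the $H-\frac12$ derivatives required by Girsanov's theorem. For $H\le\frac12$ that theorem handles every bounded drift. For $H>\frac12$ it cannot: a bounded drift depending on time alone can already make the law of $X$ singular with respect to that of the driftless solution.

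The known results beyond the threshold concern additive noise. Mishura and Nualart \cite{MN} treated certain discontinuous drifts in dimension one. Weak existence for integrable drifts was proved by Butkovsky, L\^e and Mytnik \cite{BLM} and by Butkovsky and Gallay \cite{BG}. The weak uniqueness theorem of Butkovsky and Mytnik \cite{BM} requires $H\le\frac12$. Very recently, Butkovsky, Ling and Lucertini \cite{BLL} proved weak well-posedness for bounded measurable $b$, together with weak rates for the Euler scheme, in the range $\frac12<H<\frac{1+\sqrt5}{4}\approx0.809$. Thus the first thing to settle is whether a numerical scheme has anything definite to approximate.

\medskip\noindent
{\bf Question 1:} Does equation \eqref{sde} with a measurable drift determine a unique law for every $H\in(\frac12,1)$?

\medskip
The answer is yes, also for multiplicative noise and for unbounded drifts. Weak solutions are defined in Definition \ref{def}. For random vectors $\xi,\xi'$ we write $\TV(\xi,\xi')=\sup_{|f|\le1}|\EE f(\xi)-\EE f(\xi')|$.

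\begin{theorem}\label{thm1}
Let $H\in(\frac12,1)$ and assume \eqref{ell}. Let $b\in L^q([0,1];L^p(\RR^d))$, where $p,q\in[1,\infty]$ satisfy
\begin{equation}\label{lps}
\frac1q+\frac{Hd}{p}<1-H.
\end{equation}
\begin{itemize}
\item[(i)] For every $x\in\RR^d$, equation \eqref{sde} has a weak solution, and all weak solutions have the same law on $C([0,1];\RR^d)$.
\item[(ii)] If $b_j\to b$ almost everywhere and $(b_j)$ is bounded in $L^q([0,1];L^p(\RR^d))$, then the corresponding laws converge weakly.
\item[(iii)] The solutions started from $x$ and $y$ satisfy $\TV(X^x_t,X^y_t)\le Kt^{-H}|x-y|$ for $t\in(0,1]$.
\end{itemize}
\end{theorem}

The choice $p=q=\infty$ is allowed for every $H\in(\frac12,1)$. Condition \eqref{lps} says that the norm of the rescaled drift $\varepsilon^{1-H}b(\varepsilon t,\varepsilon^Hx)$ tends to zero with $\varepsilon$. At $H=\frac12$ it becomes the condition $\frac2q+\frac dp<1$ of Krylov and R\"ockner \cite{KR}. For time-independent drifts it is optimal up to the endpoint, because for $Hd/p>1-H$ there are drifts in $L^p$ for which no weak solution exists \cite{BLM}. We make no claim about the endpoint or about pathwise uniqueness.

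Once the law is identified, one can ask how fast it is reached.

\medskip\noindent
{\bf Question 2:} Does a time discretization converge to this law, and what is its exact rate?

\medskip
An implicit treatment of a discontinuous drift, as in the Crank-Nicolson scheme, leads to equations that may have no solution; $b=-\operatorname{sign}$ is an example. We therefore study \eqref{euler}.

\begin{theorem}\label{thm2}
Let $H\in(\frac12,1)$, assume \eqref{ell}, and let $b:\RR^d\to\RR^d$ be a bounded Borel function.
\begin{itemize}
\item[(i)] There is a constant $K$, depending only on $H$, $d$, $m$, $\sigma$ and an upper bound for $\sup|b|$, such that
\[
\TV(X_1,X^n_1)\le K/\vartheta_n,\qquad
\vartheta_n=\begin{cases}
n^{1-H}&\text{when $\sigma$ is constant or } H\ge\frac23,\\
n^{2H-1}&\text{otherwise.}
\end{cases}
\]
\item[(ii)] If $\sigma=I$ and $x=0$, then
\[
\liminf_{n\to\infty}\ n^{1-H}\sup_{|b|\le1}\TV(X_1,X_1^n)>0 .
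\]
\end{itemize}
\end{theorem}

The order $2H-1$ cannot be improved either. For $d=m=1$ and $b=0$, the normalized error $n^{2H-1}(X_1-X_1^n)$ converges in $L^2$ to $\frac12\sigma(X_1)\int_0^1\sigma'(X_s)ds$; see \cite{NN,HLN1}. If $\sigma>0$ and $\sigma'>0$, a strictly increasing test function detects this bias. At $H=\frac12$ the order $1-H$ agrees with the order $\frac12$ obtained for Brownian noise in \cite{BJ,JM}.

We expand the solution in powers of the drift, as in the parametrix method for diffusions and their Euler schemes \cite{KM}. For a Markov process, the term of order $k$ is a product of $k$ smoothing operators. For fBm there is no such factorization, and one has to bound a $k$-fold Gaussian integration by parts well enough to sum over $k$. Our main observation, Proposition \ref{dec}, is that for $H>\frac12$ and \emph{any} family of disjoint intervals one can split off from $B$ independent noises, one for each interval and each of the natural size. Conditionally on what is left, the factorization is restored. This is a path-valued form of local nondeterminism \cite{Pitt}, with a constant that does not depend on the number of intervals. Iterated integrations by parts against Gaussian densities were used for Brownian motion by Davie \cite{Davie}, and together with local nondeterminism for small $H$ by Ba\~nos, Nilssen and Proske \cite{BNP}.

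Section \ref{s2} collects facts on fBm and Young equations. Section \ref{s3} contains the decomposition of the noise and a gradient estimate that does not depend on the smoothness of the drift. Theorem \ref{thm1} is proved in Section \ref{s4} and Theorem \ref{thm2} in Section \ref{s5}. Two technical lemmas are proved in the appendix. The letter $K$ denotes constants that may change from line to line.

\section{Preliminaries}\label{s2}

\subsection{Fractional Brownian motions}

We refer to \cite[Chapter 5]{N} for the following facts. One can write $B_t=\int_0^t\mathcal K(t,s)\,dW_s$, where $\mathcal K$ is a deterministic kernel and $W$ is a Brownian motion generating the same filtration as $B$. We call $B$ an $(\cF_t)$-fBm if $W$ is an $(\cF_t)$-Brownian motion, and we write $\EE_r=\EE[\,\cdot\,|\cF_r]$. Then
\[
B=\bar B^r+\tilde B^r,\qquad \bar B^r=\EE[B\,|\,B_u,\ u\le r],
\]
and the Gaussian process $\tilde B^r$ is independent of $\cF_r$.

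\begin{Def}\label{def}
A weak solution of \eqref{sde} consists of a filtered probability space, an $(\cF_t)$-fBm $B$ and a continuous adapted process $X$ such that, almost surely, $X$ has finite $\gamma$-variation for some $\gamma<2$, $\int_0^1|b(t,X_t)|dt<\infty$, and \eqref{sde} holds.
\end{Def}
By the equation, a weak solution has finite $\gamma$-variation for every $\gamma>1/H$.

For a scalar fBm and a step function $\varphi$, put $B(\varphi)=\int\varphi\,dB$. Since $\bar B^r$ is an orthogonal projection,
\begin{equation}\label{condvar}
\Var\tilde B^r(\varphi)=\inf\{\Var B(\varphi-\psi):\ \psi\text{ a step function supported in }[0,r]\}.
\end{equation}
The variance of $B(\varphi)$ is a constant multiple of $\int|\hat\varphi(\xi)|^2|\xi|^{1-2H}d\xi$. As $H>\frac12$, the quantity
\[
[g]^2=\int_\RR\int_\RR\frac{|g(u)-g(v)|^2}{|u-v|^{2H}}\,du\,dv
\]
is a constant multiple of $\int|\hat g(\xi)|^2|\xi|^{2H-1}d\xi$. Hence, by the Cauchy--Schwarz inequality,
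\begin{equation}\label{dual}
\Big|\int\varphi g\Big|^2\le K\,[g]^2\,\Var B(\varphi).
\end{equation}

Fix $\beta\in(\frac12,H)$. For a path $w$ and an interval $I\subset[0,1]$, let $\|w\|_{\beta,I}$ be the H\"older seminorm on $I$, and set
\[
\omega_I(w)=|I|^\beta\|w\|_{\beta,I},\qquad \Theta_I(w)=\exp\big(A\,\omega_I(w)^{1/\beta}\big),\qquad \Theta=\Theta_{[0,1]},\qquad \Xi_r=\EE_r\Theta(B).
\]
The constant $A$ depends only on $H,\beta,d,m,\sigma$. It is taken large enough for \eqref{flow} and Lemma \ref{ker} below. The functions $\omega_I$ and $\Theta$ are convex, and
\begin{equation}\label{prodtheta}
\prod_j\Theta_{I_j}(w)\le\Theta(w)\qquad\text{for non-overlapping intervals }I_j .
\end{equation}
By Fernique's theorem, scaling and Doob's inequality, $\Theta(B)$ and $\sup_r\Xi_r$ have moments of all orders, and
\begin{equation}\label{omega}
\|\omega_I(B)\|_{L^k(\Omega)}\le K\sqrt k\,|I|^H,\qquad k\ge1.
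\end{equation}

\subsection{Young differential equations}

An equation with $C^\infty_b$ vector fields, driven by a continuous path of finite $1/\beta$-variation, has a unique solution, which depends continuously on the driver in $1/\beta$-variation \cite{FV}. We also use the following standard estimates; see \cite{HN,NS,HLN1} and \cite[Chapter 11]{FV}.

\begin{lemma}\label{young}
Let $\varphi=\varphi(y,w)$ solve $d\varphi=\sigma(\varphi)dw$ on $[0,1]$ with $\varphi_0=y$, and let $J=\nabla_y\varphi$. Then $\|\varphi\|_\beta\le K(\|w\|_\beta+\|w\|_\beta^{1/\beta})$. The map $(y,w)\mapsto\varphi$ is infinitely Fr\'echet differentiable from $\RR^d\times C^\beta$ to $C^\beta$. Each of its derivatives of positive order, and also $J^{-1}$, is bounded in norm by $K\exp(K\|w\|_\beta^{1/\beta})$, where $K$ depends on the order. The derivative of $\varphi_1$ in the direction $\int_0^\cdot g(t)dt$ is $\int_0^1J_1J_t^{-1}\sigma(\varphi_t)g(t)\,dt$.
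\end{lemma}

Let $\phi_{s,t}(\cdot\,;w)$ be the flow of the driftless equation. We omit $w$ when $w=B$, and write $\phi_I=\phi_{s,t}$ for $I=[s,t]$. Rescaling $I$ to $[0,1]$ and using Lemma \ref{young} and Young's inequality, we get for $[s',t']\subset I=[s,t]$
\begin{equation}\label{flow}
\begin{gathered}
\|\nabla\phi_{s',t'}\|_\infty\le K\Theta_I,\qquad \|\phi_{s',t'}-\id\|_{C^2}\le K\omega_I\Theta_I,\\
\sup_y|\phi_I(y)-y-\sigma(y)(w_t-w_s)|\le K\omega_I^2 .
\end{gathered}
\end{equation}
We denote the composition operators by $U_IF=U_{s,t}F=F\circ\phi_{s,t}$, so that $U_{r,t}=U_{r,s}U_{s,t}$.

A drift is called \emph{smooth} if it belongs to $C_b^\infty([0,1]\times\RR^d)$. For a smooth drift, \eqref{sde} has a flow $\Phi_{s,t}$, to which Lemma \ref{young} applies after adding time as a coordinate. The next lemma is the usual variation of constants formula. Its short proof is in Section \ref{a1}.

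\begin{lemma}\label{voc}
Let $\Phi$ be the flow associated with a smooth drift $\bar b$. Let $X$ be a continuous path of finite $1/\beta$-variation such that $dX_t=a_t\,dt+\sigma(X_t)dB_t$ on $[r_0,s]$, where $a$ is integrable. Then $r\mapsto\Phi_{r,s}(X_r)$ is absolutely continuous on $[r_0,s]$, with derivative $\nabla\Phi_{r,s}(X_r)\,(a_r-\bar b(r,X_r))$.
\end{lemma}

\subsection{Function spaces}

To treat bounded and integrable functions together, we set
\[
\|F\|_{(p)}=\sup\{\|F\mathbf 1_E\|_{L^p}:\ E\subset\RR^d,\ |E|\le1\},\qquad
\|b\|_{q,p}=\big\|\,\|b(t,\cdot)\|_{(p)}\big\|_{L^q(dt)} .
\]
These norms increase with $p$ and $q$, are bounded by the usual ones, and do not increase under mollification. Cutting $F$ at the level $2\|F\|_{(p)}$ gives
\begin{equation}\label{split}
F=F_1+F_2,\qquad \|F_1\|_{L^p}+\|F_2\|_\infty\le3\|F\|_{(p)}.
\end{equation}
With $\kappa=H+Hd/p$ and $q'=q/(q-1)$, condition \eqref{lps} reads $\kappa q'<1$. It is an open condition, so in Theorem \ref{thm1} we may and do assume that $p,q<\infty$ and use only that $\|b\|_{q,p}<\infty$.

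For $r=t_0<t_1<\dots<t_k<t_{k+1}=s$ we write $\bt=(t_1,\dots,t_k)$ and $\Delta_j=t_{j+1}-t_j$. Integrals in $d\bt$ are taken over this simplex. We recall Dirichlet's formula: for $\gamma_j>0$,
\begin{equation}\label{dir}
\int\prod_{j=0}^k\Delta_j^{\gamma_j-1}d\bt=\frac{\prod_j\Gamma(\gamma_j)}{\Gamma(\sum_j\gamma_j)}\,(s-r)^{\sum_j\gamma_j-1}.
\end{equation}

\section{Decoupling of the driving noise}\label{s3}

\subsection{Independent noises on disjoint intervals}

Let $\zeta$ be a standard $m$-dimensional Brownian bridge on $[0,1]$. For an interval $I=[a,a+\Delta]$ and a function $g$ on $[0,1]$, put
\[
g_I(t)=\Delta^{H-1}g\big((t-a)/\Delta\big)\mathbf 1_I(t),\qquad\qquad Z_I(t)=c\int_0^t\zeta_I(u)\,du,
\]
where $c>0$ is the constant of the next proposition. The process $Z_I$ moves only during $I$, and it moves by an amount of order $|I|^H$.

\begin{prop}\label{dec}
There is $c=c(H)>0$ with the following property. Let $r\in[0,1)$, and let $I_1,\dots,I_k\subset[r,1]$ be non-overlapping intervals. Then
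\[
\tilde B^r\overset{\rm law}{=}R^0+Z_{I_1}+\dots+Z_{I_k},
\]
where the $k+1$ processes on the right are independent and $R^0$ is a centered Gaussian process with $\beta$-H\"older paths.
\end{prop}

\noindent\textit{Proof:}\quad
The components are independent, so we may take $m=1$. Let $\varphi$ be a step function, and put $V_j=\Var\int\varphi\,\zeta_{I_j}$. The Cameron--Martin space of $\zeta$ is $H_0^1(0,1)$. Hence there are $g^j\in H^1_0(0,1)$ such that
\[
\int\varphi\,g^j_{I_j}=\|(g^j)'\|_{L^2}^2=V_j .
\]
By scaling, $[g^j_{I_j}]^2=[g^j]^2\le KV_j$, where $g^j$ is extended by zero.

Let $g=\sum_jg^j_{I_j}$. For given $u$ and $v$, at most two of the differences $g^j_{I_j}(u)-g^j_{I_j}(v)$ are non-zero. Therefore
\[
[g]^2\le2\sum_j[g^j_{I_j}]^2\le K\sum_jV_j,
\]
with $K$ independent of $k$. If $\psi$ is a step function supported in $[0,r]$, then $\int\psi g=0$, and \eqref{dual} gives
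\[
\Big(\sum_jV_j\Big)^2=\Big|\int(\varphi-\psi)g\Big|^2\le K\Big(\sum_jV_j\Big)\Var B(\varphi-\psi).
\]
By \eqref{condvar}, we get $c^2\sum_jV_j\le\Var\tilde B^r(\varphi)$ with $c^2=1/K$. Thus the covariance of $\tilde B^r$ minus that of $\sum_jZ_{I_j}$ is non-negative definite. Take for $R^0$ a Gaussian process with this covariance. Its increments have smaller variance than those of $B$, so it has a $\beta$-H\"older version. \hfill$\Box$

\medskip
A single noise $Z_I$ is enough to smooth the driftless flow. For a deterministic path $w\in C^\beta$, define
\[
P_I^wF(y)=\EE\,F\big(\phi_I(y;w+Z_I)\big).
\]

\begin{lemma}\label{ker}
Let $F\in C_b^\infty(\RR^d)$, $1\le p\le\infty$ and $j\in\{0,1,2\}$. Let $\psi:\RR^d\to\RR^d$ be such that $\psi-\id\in C_b^\infty$. Then
\begin{align}
\|\nabla^jP^w_IF\|_\infty&\le K\,\Theta_I(w)\,|I|^{-jH-Hd/p}\,\|F\|_{(p)},\label{k1}\\
\|\nabla^jP^w_I(F\circ\psi-F)\|_\infty&\le K\,\Theta_I(w)\,|I|^{-(j+1)H}\,\|\psi-\id\|_{C^2}\|F\|_\infty.\label{k2}
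\end{align}
\end{lemma}
\noindent\textit{Proof:}\quad See Section \ref{a2}. \hfill$\Box$

\medskip
These two results will be combined as follows. Conditionally on $\cF_r$, the process $B$ has the law of $R+\sum_jZ_{I_j}$, where $R=\bar B^r+R^0$. To \emph{decouple on $I_1,\dots,I_k$} means to make this replacement and to integrate out the $Z_{I_j}$ with $R$ fixed. Consider a product of linear operators in which $U_{I_j}$ is the only factor that depends on the increments of $B$ in $I_j$. Decoupling replaces each $U_{I_j}$ by $P_{I_j}:=P^R_{I_j}$, and the remaining factors are evaluated along $R$.

By Jensen's inequality, $\EE_r\Psi(R)\le\EE_r\Psi(B)$ for every non-negative continuous convex functional $\Psi$. So \eqref{omega} holds for $R$, the moments of $\Theta(R)$ are bounded uniformly, and by \eqref{prodtheta}
\begin{equation}\label{jensen}
\EE_r\prod_j\Theta_{I_j}(R)\le\Xi_r .
\end{equation}
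For a single interval this yields
\begin{equation}\label{one}
\|\nabla^j\EE_rU_{r,t}F\|_\infty\le K\,\Xi_r\,(t-r)^{-jH-Hd/p}\|F\|_{(p)},\qquad j=0,1.
\end{equation}

\subsection{A uniform gradient estimate}

\begin{prop}\label{grad}
Let $b$ be a smooth drift with flow $\Phi$, assume \eqref{lps}, and let $0\le r<s\le1$. Let $F:\RR^d\to[-1,1]$ be a smooth random function, determined by the increments of $B$ on $[s,1]$. Suppose that each derivative of $F$ is bounded by a random variable with moments of all orders. Then
\[
\|\nabla\,\EE_r[F\circ\Phi_{r,s}]\|_\infty\le K\,\Xi_r\,(s-r)^{-H},
\]
where $K$ depends on $b$ only through an upper bound for $\|b\|_{q,p}$.
\end{prop}

\noindent\textit{Proof:}\quad
Write $S_{r,t}G=G\circ\Phi_{r,t}$ and $L_tG=b(t,\cdot)\cdot\nabla G$. Lemma \ref{voc}, applied with $\bar b=0$, gives $S_{r,s}=U_{r,s}+\int_r^sS_{r,t}L_tU_{t,s}\,dt$. Iterating, we get for every $N$ the pathwise identity
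\begin{equation}\label{dyson}
\begin{aligned}
S_{r,s}F={}&\sum_{k=0}^{N-1}\int U_{r,t_1}L_{t_1}U_{t_1,t_2}\cdots L_{t_k}U_{t_k,s}F\,d\bt\\
&+\int S_{r,t_1}L_{t_1}U_{t_1,t_2}\cdots L_{t_N}U_{t_N,s}F\,d\bt .
\end{aligned}
\end{equation}
By Lemma \ref{young}, the integrands and their derivatives are bounded by random variables with all moments. So $\EE_r$ commutes with the integrals and with $\nabla$.

In the last term we decouple on $[t_j,t_{j+1}]$, $1\le j\le N$. Then $S_{r,t_1}$ and $F$ are determined by $R$, and $S_{r,t_1}$ is a contraction in the supremum norm. By \eqref{k1} with $p=\infty$, \eqref{jensen} and \eqref{dir}, the conditional expectation of this term is at most
\[
\Xi_r\,(K\|b\|_\infty)^N\int\prod_{j=1}^N\Delta_j^{-H}d\bt\le\frac{\Xi_r\,(K\|b\|_\infty)^N}{\Gamma(N(1-H)+1)},
\]
which tends to zero. Thus $\EE_rS_{r,s}F=\sum_{k\ge0}u_k$, where $u_k$ is the conditional expectation of the $k$th term in \eqref{dyson}.

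In $u_k$ we decouple on all the intervals $I_j=[t_j,t_{j+1}]$, $0\le j\le k$, and obtain
\[
u_k=\int\EE_r\big[P_{I_0}L_{t_1}P_{I_1}\cdots L_{t_k}P_{I_k}F\big]\,d\bt .
\]
We have $\|L_tG\|_{(p)}\le\|b(t,\cdot)\|_{(p)}\|\nabla G\|_\infty$. Apply \eqref{k1} from right to left, with $p=\infty$ for $P_{I_k}$. Then \eqref{jensen}, H\"older's inequality and \eqref{dir} give
\begin{align*}
\|\nabla u_k\|_\infty&\le K^{k+1}\,\Xi_r\int\Delta_k^{-H}\prod_{j=1}^k\Delta_{j-1}^{-\kappa}\|b(t_j,\cdot)\|_{(p)}\,d\bt\\
&\le\frac{K^{k+1}\|b\|_{q,p}^k}{\Gamma\big(k(1-\kappa q')+1-Hq'\big)^{1/q'}}\ \Xi_r\,(s-r)^{-H}.
\end{align*}
Since $\kappa q'<1$, these bounds are summable in $k$. \hfill$\Box$

\section{Weak existence and uniqueness}\label{s4}

\noindent\textit{Proof of Theorem \ref{thm1}:}\quad
There are four steps. Fix $\theta>1$ so close to $1$ that $\bar p=p/\theta$ and $\bar q=q/\theta$ still satisfy \eqref{lps}, and put $\bar\kappa=H+Hd/\bar p$. By truncation and mollification we choose smooth drifts $\bar b_l$ such that $\bar b_l\to b$ almost everywhere and $\|\bar b_l\|_{q,p}\le\|b\|_{q,p}$.

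\step{Step 1: An occupation estimate.}
We show that every weak solution satisfies
\begin{equation}\label{kry}
\EE\int_0^1|g(t,X_t)|^\theta dt\le K\|g\|_{q,p}^\theta\qquad\text{for all Borel functions }g,
\end{equation}
where $K$ depends on $b$ only through an upper bound for $\|b\|_{q,p}$.

Put $a_r=b(r,X_r)$, and let $\tau$ be the first time at which $\int_0^t|a_r|\,\Xi_r\,dr$ reaches a given level $M$, with $\tau=1$ if there is none. For a non-negative $F\in C_b^\infty$, Lemma \ref{voc} with $\bar b=0$ gives
\[
F(X_t)\mathbf 1_{\{t\le\tau\}}\le U_{t\wedge\tau,t}F(X_{t\wedge\tau})=U_{0,t}F(x)+\int_0^{t\wedge\tau}a_r\cdot\nabla U_{r,t}F(X_r)\,dr .
\]
The last integral is absolutely integrable, by \eqref{flow} and the choice of $\tau$. Conditioning its integrand on $\cF_r$ and using \eqref{one}, we get
\[
\EE\big[F(X_t)\mathbf 1_{\{t\le\tau\}}\big]\le K\|F\|_{(\bar p)}\Big(t^{-\bar\kappa}+\int_0^t(t-r)^{-\bar\kappa}\,\EE\big[\mathbf 1_{\{r<\tau\}}|a_r|\,\Xi_r\big]dr\Big).
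\]
The right-hand side is finite for almost every $t$. For such $t$, the measure on the left vanishes on compact Lebesgue null sets, since $\bar p<\infty$. Mollification and truncation then extend the inequality to all Borel $F\ge0$. Take $F=|g(t,\cdot)|^\theta$ and integrate in $t$. As $\bar\kappa\bar q'<1$, H\"older's inequality yields
\begin{equation}\label{kry2}
\EE\int_0^\tau|g(t,X_t)|^\theta dt\le K\|g\|_{q,p}^\theta\Big(1+\EE\int_0^\tau|a_r|\,\Xi_r\,dr\Big).
\end{equation}
With $g=b$, this shows first that $N_\tau=\EE\int_0^\tau|a_r|^\theta dr$ is finite. Since $\sup_r\Xi_r$ has all moments, it then shows that $N_\tau\le K(1+N_\tau^{1/\theta})$. Hence $N_\tau\le K$ uniformly in $M$. Letting $M\to\infty$ in \eqref{kry2} proves \eqref{kry}.

We will use the following consequence. Let $\mathcal X$ be a tight family of continuous processes that satisfy \eqref{kry} with a common constant. If $g_l\to0$ almost everywhere and $\sup_l\|g_l\|_{q,p}<\infty$, then
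\begin{equation}\label{vit}
\lim_{l\to\infty}\ \sup_{X\in\mathcal X}\ \EE\int_0^1|g_l(t,X_t)|^{\theta'}dt=0\qquad\text{for }1\le\theta'<\theta .
\end{equation}
Indeed, for $\delta,M>0$ the indicator of $\{(t,z):|g_l(t,z)|>\delta,\ |z|\le M\}$ tends to zero in the norm $\|\cdot\|_{q,p}$. By \eqref{kry} and tightness, $g_l(t,X_t)$ tends to zero in measure on $[0,1]\times\Omega$, uniformly over $\mathcal X$. It is also bounded in $L^\theta$, which gives \eqref{vit}.

\step{Step 2: Uniqueness in law.}
Let $X$ be a weak solution, and let $\Phi^l$ be the flow with drift $\bar b_l$ driven by the same fBm. The law of $X^l=\Phi^l_{0,\cdot}(x)$ does not depend on the probability space. Fix $f_1,\dots,f_N\in C_b^\infty$ with values in $[-1,1]$, and distinct times $s_1,\dots,s_N\in(0,1)$. Set
\[
\Psi_{\mathbf s}(X)=\prod_{i=1}^Nf_i(X_{s_i}).
\]
Let $X^{[r]}$ be the path that equals $X$ on $[0,r]$ and $\Phi^l_{r,\cdot}(X_r)$ on $[r,1]$. Thus $X^{[0]}=X^l$ and $X^{[1]}=X$. For $r<\max_is_i$, let $s(r)$ be the smallest $s_i$ larger than $r$, and put
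\[
F_r(z)=\prod_{i:\,s_i>r}f_i\big(\Phi^l_{s(r),s_i}(z)\big).
\]
By Lemma \ref{voc},
\[
\Psi_{\mathbf s}(X)-\Psi_{\mathbf s}(X^l)=\int_0^{\max_is_i}\Big(\prod_{i:\,s_i\le r}f_i(X_{s_i})\Big)\,(b-\bar b_l)(r,X_r)\cdot\nabla\big[F_r\circ\Phi^l_{r,s(r)}\big](X_r)\,dr .
\]
The integrand is absolutely integrable, by \eqref{kry} and Lemma \ref{young}. The function $F_r$ is determined by the increments of $B$ after time $s(r)$, so Proposition \ref{grad} applies to it. Conditioning on $\cF_r$, we obtain
\[
|\EE\Psi_{\mathbf s}(X)-\EE\Psi_{\mathbf s}(X^l)|\le K\int_0^1\sum_{i=1}^N|s_i-r|^{-H}\ \EE\big[|b-\bar b_l|(r,X_r)\,\Xi_r\big]\,dr,
\]
with $K$ independent of $l$ and $\mathbf s$. Integration over $\mathbf s\in[0,1]^N$ removes the singularity:
\[
\int_{[0,1]^N}|\EE\Psi_{\mathbf s}(X)-\EE\Psi_{\mathbf s}(X^l)|\,d\mathbf s\le KN\,\EE\int_0^1|b-\bar b_l|(r,X_r)\,\Xi_r\,dr .
\]
The right-hand side tends to zero, by H\"older's inequality and \eqref{vit}. Consequently any two weak solutions give the same value to $\EE\Psi_{\mathbf s}$ for almost every $\mathbf s$, and by continuity for every $\mathbf s$. They therefore have the same finite-dimensional distributions.

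\step{Step 3: Limits of solutions are solutions.}
Let $b_j\to b$ almost everywhere, with $\sup_j\|b_j\|_{q,p}<\infty$. Let $X^j$ be a weak solution with drift $b_j$, driven by $B^j$ with underlying Brownian motion $W^j$. Put $Y^j_t=\int_0^tb_j(s,X^j_s)ds$.

By \eqref{kry}, the processes $Y^j$ are bounded in probability in $W^{1,\theta}(0,1)$. Bounded sets of this space are relatively compact in $1/\beta$-variation, and so are bounded sets of $C^{\beta'}$ for $\beta<\beta'<H$. Pass to a subsequence and use Skorohod's representation. We may then assume that, almost surely, $(Y^j,B^j)\to(Y,B)$ in $1/\beta$-variation and $W^j\to W$ uniformly. By continuity of the solution map, $X^j$ converges uniformly to the solution $X$ of
\[
X_t=x+Y_t+\int_0^t\sigma(X_s)\,dB_s .
\]
The pair $(B,W)$ has the same law as $(B^j,W^j)$. The increments of $W$ after time $r$ are independent of $(Y,W)|_{[0,r]}$, since independence is preserved under weak limits. So $B$ is an fBm for the filtration generated by $(Y,W)$, and $X$ is adapted to this filtration.

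The estimate \eqref{kry} passes to $X$ for bounded continuous $g$, and then for Borel $g$ as in Step 1. Now
\begin{align*}
|b_j(t,X^j_t)-b(t,X_t)|\le{}&|b_j-b|(t,X^j_t)+|b-\bar b_l|(t,X^j_t)\\
&+|\bar b_l(t,X^j_t)-\bar b_l(t,X_t)|+|\bar b_l-b|(t,X_t).
\end{align*}
Integrate over $[0,1]\times\Omega$, let $j\to\infty$ and then $l\to\infty$. The third term vanishes by dominated convergence, and the others by \eqref{vit}. Hence $Y_t=\int_0^tb(s,X_s)ds$, and $X$ is a weak solution with drift $b$.

\step{Step 4: Conclusion.}
For the smooth drifts $b_j=\bar b_j$ solutions exist, so Step 3 gives a weak solution. Together with Step 2 this proves (i). For a general sequence $(b_j)$, Step 3 shows that every subsequence of the laws has a further subsequence converging to the unique law with drift $b$. This proves (ii). Finally, Proposition \ref{grad} with $r=0$ gives the bound in (iii) for the drifts $\bar b_l$ and smooth test functions, uniformly in $l$. It passes to the limit by the convergence just proved, and smooth test functions suffice to compute $\TV$. \hfill$\Box$

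\section{The rate of convergence}\label{s5}

Let $\iota=0$ if $\sigma$ is constant and $\iota=1$ otherwise, and put
\[
\rho=h^{1-H}+\iota h^{2H-1}\le2/\vartheta_n,\qquad k_0=\lceil\log n\rceil .
\]
Since $H/2\ge\min(1-H,2H-1)$, we have $\iota h^{H/2}\le\rho$. We may assume that $n$ is large, because $\TV\le2$.

\medskip
\noindent\textit{Proof of Theorem \ref{thm2}:}\quad Part (i) is proved in Steps 1--5, and part (ii) in Step 6.

\step{Step 1: Reduction to smooth data.}
It suffices to bound $|\EE f(X_1)-\EE f(X^n_1)|$ for $f\in C_b^\infty$ with $|f|\le1$. Suppose that the bound is known for smooth drifts, with a constant depending on $b$ only through $\sup|b|$. Locally uniform approximation and Theorem \ref{thm1}(ii) extend it to bounded continuous drifts.

For a Borel drift $b$ and fixed $n$, let $\nu$ be the sum of a standard Gaussian measure and the laws of $X^n_{ih}$, $0\le i<n$. By Lusin's theorem there are continuous $b_j$ with $|b_j|\le\sup|b|$ and $\nu(b_j\ne b)\le2^{-j}$. The schemes with drifts $b_j$ and $b$ coincide with probability at least $1-2^{-j}$. Also $b_j\to b$ almost everywhere, so Theorem \ref{thm1}(ii) applies again. From now on $b$ is smooth, and $L=b\cdot\nabla$.

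\step{Step 2: Two expansions.}
By the proof of Proposition \ref{grad},
\begin{equation}\label{ex1}
\EE f(X_1)=\sum_{k\ge0}\int\mathcal A(\bt)\,d\bt,\qquad \mathcal A(\bt)=\EE\big[U_{0,t_1}LU_{t_1,t_2}\cdots LU_{t_k,1}f(x)\big],
\end{equation}
and $|\mathcal A(\bt)|\le K^k\prod_{j=1}^k\Delta_j^{-H}$.

For the scheme, consider the cells $Q_i=[ih,(i+1)h]$ and the operators
\[
T_iF(y)=F\big(y+hb(y)+\sigma(y)(B_{(i+1)h}-B_{ih})\big),\qquad D_i=T_i-U_{Q_i}.
\]
Then $f(X^n_1)=T_0\cdots T_{n-1}f(x)$. Given $\bi=(i_1<\dots<i_k)$, the cells $Q_{i_1},\dots,Q_{i_k}$ leave $k+1$ \emph{gaps} $I_0,\dots,I_k$ in $[0,1]$. Their lengths $g_0,\dots,g_k$ are multiples of $h$, possibly zero, and add up to $1-kh$. Set
\[
\cC(\bi)=\EE\big[U_{I_0}D_{i_1}U_{I_1}\cdots D_{i_k}U_{I_k}f(x)\big],
\]
and define $\cC'(\bi)$ in the same way with $T_0\cdots T_{i_1-1}$ in place of $U_{I_0}$. We iterate the identity
\[
T_0\cdots T_{l-1}=U_{0,lh}+\sum_{i<l}T_0\cdots T_{i-1}D_iU_{(i+1)h,lh}
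\]
and get
\begin{equation}\label{ex2}
\EE f(X_1^n)=\sum_{k<k_0}\ \sum_{i_1<\dots<i_k}\cC(\bi)+\sum_{i_1<\dots<i_{k_0}}\cC'(\bi).
\end{equation}
The terms with $k=0$ in \eqref{ex1} and \eqref{ex2} are equal.

Call $\bi$ \emph{regular} if all its gaps have positive length. For regular $\bi$, let $\bar\cC(\bi)$ be the integral of $\mathcal A$ over $Q_{i_1}\times\dots\times Q_{i_k}$. It is given by the formula for $\cC(\bi)$ with $D_i$ replaced by
\[
\bar D_i=\int_{Q_i}U_{ih,t}\,L\,U_{t,(i+1)h}\,dt .
\]
These boxes cover all $\bt$ with $\min_{0\le j\le k}\Delta_j>2h$. By \eqref{dir}, the integral of $|\mathcal A|$ over the rest of the simplex is at most $K^kh^{1-H}/\Gamma(k(1-H))$. The terms with $k\ge k_0$ in \eqref{ex1} add up to at most $Ke^{-k_0}\le Kh$. Therefore
\begin{equation}\label{ex3}
\Big|\EE f(X_1)-\EE U_{0,1}f(x)-\sum_{1\le k<k_0}\ \sum_{\bi\text{ regular}}\bar\cC(\bi)\Big|\le Kh^{1-H}.
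\end{equation}

\step{Step 3: Bounds for the terms of the scheme.}
Fix $\bi$ with $1\le k\le k_0$. For each $j\ge1$ we decouple on the gap $I_j$ if $g_j>0$, and on the cell $Q_{i_j}$ if $g_j=0$. Write $\omega_j=\omega_{Q_{i_j}}(R)$. The symbol $\lesssim$ will hide a constant and a bounded number of factors $\Theta_I(R)$, where $I$ is the cell under consideration or an adjacent gap. By \eqref{prodtheta}, the product of all the hidden factors $\Theta_I(R)$ is at most a fixed power of $\Theta(R)$. It is thus bounded in $L^4(\Omega)$. Operator norms refer to the supremum norm.

Suppose that $g_j>0$. By \eqref{flow},
\begin{equation}\label{D}
\|D_{i_j}G\|_\infty\lesssim(h+\iota\omega_j^2)\|\nabla G\|_\infty,\qquad\|\bar D_{i_j}G\|_\infty\lesssim h\|\nabla G\|_\infty,
\end{equation}
and so \eqref{k1} gives
\begin{equation}\label{D1}
\|D_{i_j}P_{I_j}\|\lesssim(h+\iota\omega_j^2)\,g_j^{-H}.
\end{equation}

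Suppose now that $g_j=0$. Given $R$, let $\chi_0=y+\sigma(y)(B_{(i_j+1)h}-B_{i_jh})$ and $\chi_1=\phi_{Q_{i_j}}(y)$. The vector $\chi_0$ is Gaussian with covariance at least $K^{-1}h^{2H}I$. Adding $hb(y)$ to it changes its law by at most $Kh^{1-H}\sup|b|$ in total variation. If $\iota=0$, then $\chi_0=\chi_1$. If $\iota=1$, mollify a test function $F$, $|F|\le1$, at a scale $\varepsilon$. This changes $\EE F(\chi_0)$ and $\EE F(\chi_1)$ by $\lesssim\varepsilon h^{-H}$; for $\chi_1$ use \eqref{k2} with translations. The mollified function has Lipschitz constant $K/\varepsilon$, and $\EE|\chi_0-\chi_1|\le K(\omega_j^2+h^{2H})$ by \eqref{flow}. Choosing $\varepsilon=h^{H/2}(\omega_j+h^H)$, we find that the average of $D_{i_j}$ over the noise $Z_{Q_{i_j}}$ has norm
\begin{equation}\label{D0}
\lesssim h^{1-H}+\iota h^{-H/2}(\omega_j+h^H).
\end{equation}

We next take the expectation of the product of the $k$ bounds \eqref{D1} and \eqref{D0}. In H\"older's inequality we put the hidden factors in $L^4$, one distinguished factor in $L^4$, and each of the others in $L^{2k}$. Define weights by
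\begin{align*}
v(g)&=hg^{-H},&\tilde v(g)&=hg^{-H}\big(\iota h^{2H-1}+h^Hg^{-H}\big)\qquad\text{for }g>0,\\
v(0)&=h^{(1-H)/2},&\tilde v(0)&=\rho .
\end{align*}
Since $k\le k_0$ and $n$ is large, \eqref{omega} shows that the $j$th factor has $L^{2k}$ and $L^4$ norms at most $Kv(g_j)$. If $g_j=0$, its $L^4$ norm is even at most $K\rho$. The operators $U_{I_0}$ and $T_0\cdots T_{i_1-1}$ are contractions determined by $R$. Hence
\begin{equation}\label{Cbound}
|\cC(\bi)|+|\cC'(\bi)|\le K^k\prod_{j=1}^kv(g_j),
\end{equation}
and here one factor $v(0)$, if there is any, may be replaced by $\tilde v(0)$. Put
\[
\Pi_l(\bi)=h^{-1}\,\tilde v(g_l)\prod_{0\le j\le k,\ j\ne l}v(g_j),\qquad0\le l\le k .
\]
As $h^{-1}v(g_0)\ge1$ and $h^{-1}\tilde v(0)\ge1$, we conclude that
\begin{equation}\label{irr}
|\cC(\bi)|\le K^k\sum_{l=0}^k\Pi_l(\bi)\qquad\text{if $\bi$ is not regular.}
\end{equation}

\step{Step 4: Comparison of the regular terms.}
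Let $\bi$ be regular, and decouple on all $k+1$ gaps. Replacing one factor at a time, we write $\cC(\bi)-\bar\cC(\bi)$ as the sum over $1\le l\le k$ of
\begin{equation}\label{tel}
\EE\big[P_{I_0}D_{i_1}P_{I_1}\cdots P_{I_{l-1}}\,(D_{i_l}-\bar D_{i_l})\,P_{I_l}\bar D_{i_{l+1}}\cdots\bar D_{i_k}P_{I_k}f(x)\big].
\end{equation}
With $i=i_l$, we split $D_i-\bar D_i=M_1-M_2$, where
\[
M_1=D_i-hL-\int_{Q_i}U_{ih,t}L\,(U_{t,(i+1)h}-\id)\,dt,\qquad M_2=\int_{Q_i}(U_{ih,t}-\id)L\,dt .
\]
The mean value theorem and \eqref{flow} give
\[
\|M_1G\|_\infty\lesssim\iota\omega_l^2\|\nabla G\|_\infty+h(h+\omega_l)\big(\|\nabla G\|_\infty+\|\nabla^2G\|_\infty\big).
\]
Thus, by \eqref{k1},
\[
\|M_1P_{I_l}\|\lesssim hg_l^{-H}\big(\iota\omega_l^2/h+(h+\omega_l)g_l^{-H}\big).
\]
In $M_2$ the difference operator acts on $LG$, whose derivatives we do not control. We move it onto the preceding gap by means of \eqref{k2} and \eqref{flow}:
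\[
\|\nabla^jP_{I_{l-1}}M_2P_{I_l}\|\lesssim g_{l-1}^{-jH}\cdot\omega_l\,g_{l-1}^{-H}\cdot hg_l^{-H},\qquad j=0,1.
\]
We use $j=0$ when $l=1$. When $l\ge2$ we use $j=1$, together with the bound \eqref{D} for $D_{i_{l-1}}$. All the other factors in \eqref{tel} are bounded by \eqref{D} and \eqref{k1}.

Now apply H\"older's inequality as in Step 3, distinguishing the factor that contains $\omega_l$. The part of \eqref{tel} coming from $M_1$ is at most $K^k\Pi_l$, and the part coming from $M_2$ is at most $K^k\Pi_{l-1}$. Therefore
\begin{equation}\label{reg}
|\cC(\bi)-\bar\cC(\bi)|\le K^k\sum_{l=0}^k\Pi_l(\bi)\qquad\text{if $\bi$ is regular.}
\end{equation}

\step{Step 5: Summation.}
In the following sums $g$ runs over the multiples of $h$ in $[0,1]$. For $\lambda>0$ we have
\[
S:=\sum_gv(g)e^{-\lambda g}\le h^{(1-H)/2}+\Gamma(1-H)\lambda^{H-1},\qquad\qquad\sum_g\tilde v(g)\le K\rho .
\]
The second bound uses $2H>1$. The sum of $\prod v(g_j)$ over any $k'$ gaps of total length at most $1$ is bounded by $e^\lambda S^{k'}$. Let $K\ge1$ be the largest of the constants in \eqref{Cbound}, \eqref{irr} and \eqref{reg}. Fix $\lambda$ so large that $KS\le e^{-1}$ for all large $n$. By \eqref{Cbound}, the last sum in \eqref{ex2} is then at most $e^{\lambda-k_0}\le e^\lambda h$.

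To sum $\Pi_l(\bi)$, note that the longest gap has a length $g_*\ge1/(4k)$, which is determined by the other $k$ lengths. Moreover,
\[
h^{-1}v(g_*)\le4k,\qquad h^{-1}\tilde v(g_*)\le16k^2\rho .
\]
Summing over the position of the longest gap and over the other lengths, we get
\[
\sum_{i_1<\dots<i_k}\Pi_l(\bi)\le K'k^3\rho\,e^\lambda S^{k-1}.
\]
So the terms of order $k$ in \eqref{irr} and \eqref{reg} contribute at most $K''k^4e^{-k}\rho$, which is summable in $k$. Together with \eqref{ex2} and \eqref{ex3}, this proves (i).

\step{Step 6: The lower bound.}
Let $\sigma=I$ and $x=0$. We let $b$ and $f$ act on the first coordinate only, so we may assume that $d=1$. For $0<\delta\le1$ and $N=n^H$, take
\[
b(z)=\delta\sin(Nz),\qquad f(z)=\cos(Nz).
\]
Since $\iota=0$, each bound used above for $L$, $D_i$, $\bar D_i$, $M_1$ and $M_2$ carries a factor $\sup|b|=\delta$. The terms of order $k\ge2$ therefore contribute at most $K\delta^2h^{1-H}+Kh$ to $\EE f(X_1)-\EE f(X_1^n)$, with $K$ independent of $\delta$. The terms of order one contribute
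\[
\mathcal E_1=\int_0^1\EE\big[b(B_t)f'(B_1)\big]dt-\sum_{i=0}^{n-1}\EE\big[f(B_1+hb(B_{ih}))-f(B_1)\big].
\]
By Proposition \ref{dec}, the conditional variance of $B_1$ given $\cF_{ih}$ is at least $K^{-1}(1-ih)^{2H}$. Taylor's formula for the Gaussian convolution of $f$ shows that the $i$th summand equals
\[
h\,\EE\big[b(B_{ih})f'(B_1)\big]+O\big(h^2(1-ih)^{-2H}\big).
\]
These remainders add up to $O(h^{2-2H})$. Since $\Var(B_t+B_1)\ge1$,
\[
\EE\big[b(B_t)f'(B_1)\big]=-\frac{\delta N}{2}\Big(e^{-(n(1-t))^{2H}/2}+O(e^{-N^2/2})\Big).
\]
It follows that $\mathcal E_1=-\frac\delta2h^{1-H}(c_*+o(1))$, where
\[
c_*=\int_0^\infty e^{-u^{2H}/2}du-\sum_{j\ge1}e^{-j^{2H}/2}>0 .
\]
Hence $\liminf_nn^{1-H}|\EE f(X_1)-\EE f(X^n_1)|\ge c_*\delta/2-K\delta^2$, which is positive for small $\delta$. \hfill$\Box$

\section{Appendix}

\subsection{Proof of Lemma \ref{voc}}\label{a1}

Let $\varpi(r,r')\ge r'-r$ be a control for the $1/\beta$-variation of $X$ and $B$. By Young's inequality, both $X_{r'}$ and $\Phi_{r,r'}(X_r)$ equal $X_r+\sigma(X_r)(B_{r'}-B_r)$ plus the integral of their drift, up to an error $O(\varpi(r,r')^{2\beta})$. Hence
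\[
X_{r'}-\Phi_{r,r'}(X_r)=\int_r^{r'}\big(a_u-\bar b(u,X_u)\big)du+O\big(\varpi(r,r')^{2\beta}\big).
\]
By the flow property,
\[
\Phi_{r',s}(X_{r'})-\Phi_{r,s}(X_r)=\Phi_{r',s}(X_{r'})-\Phi_{r',s}\big(\Phi_{r,r'}(X_r)\big).
\]
Apply Taylor's formula and sum over a partition whose mesh tends to zero. The error terms vanish because $2\beta>1$. The main terms converge to the integral of the stated derivative, because $(r,y)\mapsto\nabla\Phi_{r,s}(y)$ is continuous. \hfill$\Box$

\subsection{Proof of Lemma \ref{ker}}\label{a2}

Rescale $I$ to $[0,1]$, and keep the letter $w$ for the rescaled path, so that $\|w\|_\beta=\omega_I$. With $\epsilon=c|I|^H$ and $Z=\int_0^\cdot\zeta(u)du$, we have
\[
P_I^wF(y)=\EE F(\xi),\qquad \xi=\varphi_1(y,w+\epsilon Z).
\]
We use Malliavin calculus with respect to the bridge $\zeta$. Call a quantity \emph{admissible} if it is at most $K\exp(K\omega_I^{1/\beta})$, uniformly in $y$, $I$ and $w$.

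\step{Step 1: Sobolev norms.}
Put $\mathcal N=\epsilon^{-1}(\xi-\varphi_1(y,w))$. By Lemma \ref{young}, the variables $\mathcal N$ and $\partial_y^\alpha\xi$, $|\alpha|\ge1$, together with each of their Fr\'echet derivatives in $Z$, are bounded by
\[
\Lambda=K\exp\big(K\omega_I^{1/\beta}+K\|Z\|_\beta^{1/\beta}\big),
\]
where $K$ depends on the order of differentiation. For a continuous $k$-linear form $\ell$ on $C^\beta$, the squared Hilbert--Schmidt norm on the Cameron--Martin space equals $\EE|\ell(Z^1,\dots,Z^k)|^2$, where the $Z^i$ are independent copies of $Z$. It is therefore at most $K\|\ell\|^2$. By Fernique's theorem, all the Malliavin--Sobolev norms of $\mathcal N$ and $\partial_y^\alpha\xi$ are admissible.

\step{Step 2: Non-degeneracy.}
For a unit vector $e\in\RR^d$, the derivative of $e\cdot\mathcal N$ in the direction $g\in H^1_0(0,1)$ is $\int_0^1\mu(t)\cdot g(t)\,dt$, where
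\[
\mu(t)=\big(J_1J_t^{-1}\sigma(\varphi_t)\big)^*e .
\]
By \eqref{ell} and Lemma \ref{young}, $|\mu(1)|\ge\sqrt{\lambda_0}$ and $\|\mu\|_\beta\le\Lambda$. Let $\delta=\min\{1,(\sqrt{\lambda_0}/(2\Lambda))^{1/\beta}\}$. Take for $g$ the unit vector $\mu(1)/|\mu(1)|$ multiplied by the tent function of height one on $[1-\delta,1]$. Then
\[
\int_0^1\mu\cdot g\ge\sqrt{\lambda_0}\,\delta/4,\qquad\|g'\|^2_{L^2}=4/\delta .
\]
So the smallest eigenvalue of the Malliavin matrix of $\mathcal N$ is at least $\lambda_0\delta^3/64$, and all the moments of the inverse matrix are admissible.

\step{Step 3: Integration by parts.}
By the chain rule, $\partial_y^\alpha\EE[(\partial^{\alpha'}F)(\xi)]$ is a finite sum of terms $\EE[(\partial^\gamma F)(\xi)\,G]$. Here $|\gamma|\le|\alpha|+|\alpha'|$, and $G$ is a polynomial in the $y$-derivatives of $\xi$. The integration by parts formula \cite[Proposition 2.1.4]{N}, applied to $\mathcal N$, turns such a term into $\epsilon^{-|\gamma|}\EE[F(\xi)\,G_\gamma]$. The $L^2$ norm of the weight $G_\gamma$ is bounded by a polynomial in finitely many of the norms estimated in Steps 1 and 2. If $A$ is large enough, we conclude that for $|\alpha|\le2$ and $|\alpha'|\le d$,
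\begin{equation}\label{ibp}
\|\partial^\alpha P^w_I\partial^{\alpha'}F\|_\infty\le K\,\Theta_I(w)\,|I|^{-H(|\alpha|+|\alpha'|)}\|F\|_\infty .
\end{equation}

In particular, $F\mapsto\partial^\alpha P_I^wF(y)$ is integration against a signed measure of total mass at most $K\Theta_I|I|^{-H|\alpha|}$. Every $F\in C_c^\infty$ can be written as $\partial_1\cdots\partial_d\tilde F$ with $\|\tilde F\|_\infty\le\|F\|_{L^1}$. By \eqref{ibp}, this measure therefore has a density bounded by $K\Theta_I|I|^{-H(|\alpha|+d)}$. H\"older's inequality and \eqref{split} now give \eqref{k1}.

It remains to prove \eqref{k2}. If $\|\psi-\id\|_{C^2}$ is larger than a small constant depending on $d$, it follows from \eqref{k1} with $p=\infty$. Otherwise, for $0\le u\le1$, put
\[
\psi_u=\id+u(\psi-\id),\qquad F_u=F\circ\psi_u,\qquad V_u=(\nabla\psi_u)^{-1}(\psi-\id).
\]
Then $\|V_u\|_{C^1}\le K\|\psi-\id\|_{C^2}$, and
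\[
F\circ\psi-F=\int_0^1V_u\cdot\nabla F_u\,du=\int_0^1\big(\operatorname{div}(F_uV_u)-F_u\operatorname{div}V_u\big)\,du .
\]
The estimate \eqref{k2} follows from \eqref{ibp} with $|\alpha'|\le1$. \hfill$\Box$

\end{document}
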